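# A Sharp Threshold for Derandomizing Inference in Bayesian Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when approximate inference in a Bayesian network can be carried out without randomness. Forward sampling estimates any marginal to additive error $\varepsilon$ in polynomial time. Known deterministic methods need small depth, small treewidth, or noise strong enough for a coupling argument. We propose the Localized Marginal Program (LMP), a linear program whose value brackets the true marginal. If every node has at most $k$ parents and every conditional probability table has contraction coefficient at most $\eta$, with $k\eta<1$, then LMP reaches error $\varepsilon$ in time $\mathrm{poly}(1/\varepsilon)$, at any depth and treewidth. This threshold is exact: for every $k\ge2$ and $\eta>1/k$, a deterministic polynomial-time algorithm exists if and only if $\mathsf{prBPP}=\mathsf{prP}$. For Boolean circuits whose gates fail with probability $\delta$, LMP works up to the Evans–Schulman bound $k(1-2\delta)^2<1$, whereas coupling criteria require $k(1-2\delta)<1$.

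## 1 Introduction

Many stochastic systems are described by a directed acyclic graph in which each node draws its value from a table indexed by the values of its parents. Diagnostic models (Pearl, 1988), circuits built from unreliable gates (von Neumann, 1956), and probabilistic cellular automata all have this form. The basic computational task is to find the probability that a few designated nodes take given values.

The randomized complexity of this task is well understood. Exact inference is NP-hard (Cooper, 1990), but simulating the network gives an additive approximation in polynomial time (Henrion, 1988). Dagum & Luby (1997) obtained relative approximations for networks without extreme conditional probabilities. They also derandomized their algorithm, at a running time of $2^{(\log n)^d}$ with $d$ linear in the depth of the network. Three difficulties stand between this and a deterministic polynomial-time algorithm.

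*First,* a deep network can have linear treewidth, so exact methods (Lauritzen & Spiegelhalter, 1988) take exponential time.

*Second,* decay of correlations does not suffice by itself. Suppose that nodes at distance $O(\log(1/\varepsilon))$ from the query can be ignored. The remaining subnetwork may still have $\mathrm{poly}(1/\varepsilon)$ nodes, and summing over their values takes time $\exp(\mathrm{poly}(1/\varepsilon))$. This matters because conditional probabilities and sums over the whole network need $\varepsilon=1/\mathrm{poly}(n)$.

*Third,* the usual way around the second difficulty is to enumerate a backward exploration or a coupling that stops quickly. For gates with $k$ inputs that fail with probability $\delta$, the standard criteria for this require $k(1-2\delta)<1$. Information already dies out under the much weaker condition $k(1-2\delta)^2<1$ (Evans & Schulman, 1999).

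This paper addresses the resulting question: *How noisy must the tables of a Bayesian network be for approximate inference to admit a deterministic polynomial-time algorithm?*

**Contributions.** We answer this question in terms of the in-degree $k$ and the contraction coefficient $\eta$ of the tables. Our algorithm, the Localized Marginal Program (LMP, Algorithm 1), returns an interval that always contains the true probability. When $k\eta<1$, the interval has length at most $\varepsilon$ after time polynomial in $1/\varepsilon$ (Theorem 3.4). Consequently, when the tables are bounded away from zero, there is a deterministic fully polynomial approximation scheme for conditional probabilities with $O(\log n)$ evidence nodes (Corollary 3.5).

We also show that the threshold cannot be moved without derandomizing all of $\mathsf{prBPP}$. For every $k\ge2$ and $\eta>1/k$, inference with constant error is $\mathsf{prBPP}$-hard, already for binary networks (Theorem 3.6). For circuits with symmetric gate failures, our upper and lower bounds on the critical value of $k(1-2\delta)^2$ differ by a factor that tends to $\pi/2$ as $k\to\infty$.

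The upper bound rests on a perturbation bound for *local models*. These are families of small distributions that obey the equations of the network but need not come from any joint distribution. We show that any two local models agree at the query up to the square root of a percolation probability (Theorem 3.3). Percolation clusters of logarithmic size can be enumerated in polynomial time, which overcomes the second difficulty above.

**Related Work.** Our results connect three lines of research.

*Information Percolation.* Evans & Schulman (1999) bounded the mutual information across a noisy circuit by a sum over paths. Polyanskiy & Wu (2017) strengthened this to a percolation probability, valid for every Bayesian network. Undirected versions appear in Abbe & Boix-Adserà (2020) and Polyanskiy & Wu (2020). These are impossibility results for communication and estimation, and they give no algorithm for marginals. They are the closest earlier work. Our one-step inequality (Lemma D.1) is the $\chi^2$ form of the inductive step of Polyanskiy & Wu (2017); see also Makur & Polyanskiy (2018). What we add is that the induction needs only linear constraints among small marginals, so it controls the feasible set of a polynomial-size linear program.

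*Deterministic Approximate Counting.* Weitz (2006) and Sly (2010) located a sharp transition between tractability and NP-hardness for the hard-core model. The transition found here separates tractability from $\mathsf{prBPP}$-hardness. Feng et al. (2023) derandomize Markov chains by enumerating a backward exploration. In a Bayesian network this requires the tables to ignore their inputs with sufficiently high probability. Moitra (2019) and Chen et al. (2025) encode couplings in linear programs. Li & Yang (2026) and Yin & Zhang (2026) treat high-temperature spin systems of unbounded degree. Our program encodes no coupling. It is a sparse relaxation in the style of Sherali & Adams (1990), and is related to the bootstrap programs for Markov chains studied by Cho & Sun (2023).

*Reliable Computation.* Our lower bound uses the bundles of von Neumann (1956) and the majority amplifier of Evans & Schulman (2003). The majority threshold in Theorem 3.6(ii) is theirs. We combine these tools to simulate circuits of arbitrary depth, in case (i) arbitrarily close to the percolation threshold.

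**Notation.** Appendix A lists the symbols. We write $x_S=(x_v)_{v\in S}$, and $d_{\rm TV}$ denotes total variation distance. For $P\ll M$, we write $\chi^2(P\|M)=\mathrm{Var}_M(P/M)$. Logarithms are natural. The classes $\mathsf{prBPP}$ and $\mathsf{prP}$ are the promise versions of $\mathsf{BPP}$ and $\mathsf P$.

## 2 Problem Setting

A Bayesian network has nodes $1,\dots,n$, numbered in topological order. Node $v$ has a set $\mathrm{pa}(v)\subseteq\{1,\dots,v-1\}$ of at most $k$ parents, a value $X_v\in[q]$, and a table $W_v(\cdot\mid x_{\mathrm{pa}(v)})$ with rational entries. The joint law is

$$\mu(x)=\prod_{v=1}^n W_v(x_v\mid x_{\mathrm{pa}(v)}).$$

We write $\mu_S$ for the law of $X_S$. Out-degree, depth and treewidth are unrestricted. We treat $k\ge2$ and $q\ge2$ as constants, and $B$ bounds the bit length of a table entry or a node name.

**Definition 2.1.** In the *inference problem*, we are given a network, a set $U$ of nodes, an event $A\subseteq[q]^U$, and $\varepsilon\in(0,1)$. We must output a number within $\varepsilon$ of $\mu_U(A)$.

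### 2.1 Noise Model

We measure the noise in a table by how much it contracts variance.

**Definition 2.2.** The *contraction coefficient* $\eta(W)$ of a table $W$ is the least $\eta\ge0$ such that

$$\mathrm{Var}\big(\mathbb E[f(X)\mid Y]\big)\le\eta\,\mathrm{Var}\big(f(X)\big)$$

for every law of the input $X$ and every real function $f$, where $Y\sim W(\cdot\mid X)$.

This is the usual strong data processing constant, and it is the same for the $\chi^2$ and Kullback–Leibler divergences (see Polyanskiy & Wu, 2017). It lies in $[0,1]$, and it is $0$ for a node without parents. A Boolean gate whose output is flipped with probability $\delta$ has coefficient at most $(1-2\delta)^2$ (Lemma B.1).

Fix numbers $\eta_v\in[\eta(W_v),1]$, and declare each node $v$ *open* independently with probability $\eta_v$. The *cluster* $\mathcal C(U)$ is the smallest set that contains $U$ and the parents of each of its open members. Define

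$$\tau_K(U):=\Pr\big[\,|\mathcal C(U)|>K\,\big].$$

Our running time bound uses the following condition, which makes this percolation subcritical.

**Assumption 2.3.** There are constants $\theta<1$ and $\bar w\ge1$, and weights $w_v\in[1,\bar w]$, such that for every $v$,

$$\eta_v\sum_{u\in\mathrm{pa}(v)}w_u\le\theta\,w_v .$$

If $\eta_v\le\eta$ for all $v$ and $k\eta<1$, the assumption holds with $w_v=1$ and $\theta=k\eta$. Nonconstant weights allow some nodes to be noiseless, as in the circuits with noisy wires of Appendix B.

## 3 Algorithm and Main Results

Section 3.1 defines LMP, and Section 3.2 states the perturbation bound behind it. Section 3.3 turns that bound into approximation guarantees, and Section 3.4 shows that the threshold is exact. Appendix C outlines the proofs.

> **Algorithm 1: Localized Marginal Program**
>
> **Parameter:** a depth $K$. **Input:** a network, a set $U$, and an event $A\subseteq[q]^U$.
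>
> 1. Build the exploration tree of depth $K$, with root $o$.
> 2. Form the linear constraints (1)–(3).
> 3. Return the minimum $p_-$ and the maximum $p_+$ of $\nu_o(A)$ subject to these constraints.

### 3.1 The Localized Marginal Program (LMP)

The *exploration tree* is a rooted binary tree. Each of its vertices $z$ carries a set $S_z$ of network nodes, called its *frontier*, and $S_o=U$. A vertex is a leaf if its frontier is empty or its depth is $K$. Otherwise, let $v_z$ be the largest node in $S_z$. The two children $z0$ and $z1$ of $z$ have frontiers

$$S_{z0}=S_z\setminus\{v_z\},\qquad S_{z1}=S_{z0}\cup\mathrm{pa}(v_z).$$

They correspond to $v_z$ being closed and open, respectively.

The variables of LMP are the entries of a vector $\nu_z\in\mathbb R^{[q]^{S_z}}$ for each vertex $z$. We require

$$\nu_z\ge0,\qquad\sum_x\nu_z(x)=1. \tag{1}$$

For each internal vertex $z$, with $v=v_z$, and for all $x\in[q]^{S_{z0}}$ and $a\in[q]$, we also require

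$$\nu_{z0}(x)=\sum_{y}\nu_{z1}(x,y), \tag{2}$$

$$\nu_z(x,a)=\sum_{y}\nu_{z1}(x,y)\,W_v\big(a\mid (x,y)_{\mathrm{pa}(v)}\big). \tag{3}$$

Here $y$ ranges over assignments to $\mathrm{pa}(v)\setminus S_{z0}$, and $a$ is the value of $v$.

**Definition 3.1.** A *local model of depth $K$* is a family $(\nu_z)$ that satisfies (1)–(3).

**Lemma 3.2.** The true marginals $\nu_z=\mu_{S_z}$ form a local model. Hence $p_-\le\mu_U(A)\le p_+$ for every network and every $K$.

Constraint (3) alone would propagate an arbitrary boundary law through $K$ nodes. In a branching network, those nodes reach only depth about $\log K$. Constraint (2) adds the requirement that the boundary law remain explainable by the network after any processed node is dropped. Dropping nodes lets the exploration follow thin sets to much greater depth.

### 3.2 Perturbation Analysis

The distributions at the leaves of depth $K$ are the boundary conditions of the program. The next theorem bounds the effect on the query of changing all of them at once, in any feasible way. It makes no assumption on the network.

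**Theorem 3.3.** Any two local models $\nu,\nu'$ of depth $K$ satisfy

$$d_{\rm TV}(\nu_o,\nu'_o)\le\sqrt{\tau_K(U)}.$$

In particular, $p_+-p_-\le\sqrt{\tau_K(U)}$.

The bound involves the *size* of the percolation cluster, whereas the information percolation bound involves the distance that the cluster reaches. This is what makes it useful for computation, since the program has size $e^{O(|U|+K)}$. The proof is in Appendix D.

### 3.3 From Perturbations to Approximation Bounds

Theorem 3.3 gives a polynomial-time algorithm whenever $\tau_K$ decays exponentially in $K$. Our main result makes this explicit and also covers the critical case.

**Theorem 3.4.**

(a) Under Assumption 2.3, LMP with

$$K=\left\lceil\max\left\{\frac{2\bar w|U|}{1-\theta},\ \frac{4k^2\bar w^2}{(1-\theta)^2}\log\frac1\varepsilon\right\}\right\rceil$$

returns an interval of length at most $\varepsilon$. It runs in deterministic time $(2^{|U|}/\varepsilon)^{C}\,\mathrm{poly}(B)$, where $C=O\big(k^3\bar w^2\log q/(1-\theta)^2\big)$.

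(b) If $\eta_v\le1/k$ for all $v$, then $K=\lceil16|U|^2/\varepsilon^4\rceil$ gives an interval of length at most $\varepsilon$, in time $e^{O(|U|^2/\varepsilon^4)}\,\mathrm{poly}(B)$.

The running time depends on $n$ only through the length of node names. The algorithm also does not need to know $\eta_v$, $\theta$ or the weights. By Lemma 3.2 it can increase $K$ until the interval is short enough.

Inverse-polynomial additive accuracy yields relative approximations.

**Corollary 3.5.** Suppose that Assumption 2.3 holds and that every table entry is at least $b>0$.

(a) For disjoint sets $Q,E$ of nodes, $\Pr[X_Q=x_Q\mid X_E=x_E]$ can be computed deterministically within relative error $\varepsilon$ in time $\mathrm{poly}(b^{-|Q|-|E|},1/\varepsilon,B)$.

(b) Let $\mu'$ be any network on the same graph with positive tables. Then $D_{\rm KL}(\mu\|\mu')$ can be computed deterministically within relative error $\varepsilon$ in time $\mathrm{poly}(n,1/b,1/\varepsilon,B)$.

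For constant $b$, part (a) is polynomial for up to $O(\log n)$ query and evidence nodes, at every depth. Proofs are in Appendix E.

### 3.4 A Lower Bound

Above the threshold, inference is as hard as derandomization in general. For odd $k$, let

$$g_k:=k\binom{k-1}{(k-1)/2}2^{-(k-1)}=(1+o(1))\sqrt{2k/\pi}.$$

A *$\delta$-noisy circuit* is a binary network whose nodes are of two kinds. Inputs are constants or independent uniform bits. Gates apply a Boolean function to their parents and then flip the result independently with probability $\delta$.

**Theorem 3.6.** Fix one of the following classes of binary networks of in-degree at most $k$.

(i) All networks with contraction coefficients at most $\eta$, where $k\ge2$ and $\eta\in(1/k,1]$ is rational.

(ii) All $\delta$-noisy circuits, where $k\ge3$ is odd, $\delta\in(0,1/2)$ is rational, and $(1-2\delta)g_k>1$.

There is a constant $\varepsilon_0>0$ such that estimating $\Pr[X_v=1]$ within $\varepsilon_0$ on this class is $\mathsf{prBPP}$-hard under deterministic polynomial-time reductions.

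The proof is in Appendix F. Together with Theorem 3.4, it classifies every pair $(k,\eta)$.

**Corollary 3.7.** Fix $k\ge2$ and a rational $\eta\in(0,1]$. Consider single-node inference on binary networks with in-degree at most $k$ and contraction coefficients at most $\eta$.

- If $k\eta<1$, it can be solved deterministically in time $\mathrm{poly}(1/\varepsilon,B)$.
- If $k\eta=1$, it can be solved deterministically in polynomial time for every fixed $\varepsilon$.
- If $k\eta>1$, it can be solved deterministically in polynomial time, either for $\varepsilon=\varepsilon_0$ or for all inverse-polynomial $\varepsilon$, if and only if $\mathsf{prBPP}=\mathsf{prP}$.

An algorithm in the third regime would therefore imply $\mathsf{NEXP}\not\subseteq\mathsf{P/poly}$ (Impagliazzo et al., 2002).

## 4 Concluding Remarks

We have shown that $k\eta=1$ is the threshold for derandomizing inference in Bayesian networks. Below it, a linear program over the marginals of small clusters certifies the answer in polynomial time. Above it, the problem is equivalent to derandomizing $\mathsf{prBPP}$.

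Three questions remain open. At $k\eta=1$, our running time is exponential in a power of $1/\varepsilon$, and we do not know whether this can be improved. For symmetric gate failures, we do not determine the complexity when $1/\sqrt k<1-2\delta\le1/g_k$. Finally, the exponent $C$ grows with $k$, so the algorithm is polynomial only for bounded in-degree.

## A Notation Summary

| Notation | Meaning |
|---|---|
| $\mathrm{pa}(v)$, $W_v$ | Parents and table of node $v$ |
| $k$, $q$, $B$ | Maximum in-degree, alphabet size, bit length |
| $\mu_S$ | True law of $X_S$ |
| $\eta_v$ | Upper bound on the contraction coefficient of $W_v$ |
| $\theta$, $w_v$, $\bar w$ | Parameters of Assumption 2.3 |
| $\mathcal C(U)$, $\tau_K(U)$ | Cluster of $U$, and the probability that it has more than $K$ nodes |
| $o$, $z0$, $z1$ | Root of the exploration tree, and the children of $z$ |
| $S_z$, $v_z$ | Frontier at $z$, and its largest node |
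| $\nu_z$ | Distribution that a local model assigns to $S_z$ |

## B Example: Noisy Circuits

We first compute the two contraction coefficients used in this paper.

**Lemma B.1.** Let $h$ map the inputs of a table into $[0,1]$, and let the output $Y$ be binary.

(a) If $\Pr[Y=1\mid x]=\delta+(1-2\delta)h(x)$, the coefficient is at most $(1-2\delta)^2$.

(b) If $\Pr[Y=1\mid x]=\eta\,h(x)$ with $\eta\in[0,1]$, the coefficient is at most $\eta$.

*Proof.* Fix an input law. On mean-zero functions, the maps $f\mapsto\mathbb E[f(X)\mid Y]$ and $g\mapsto\mathbb E[g(Y)\mid X]$ are adjoint, so they have the same norm. Since $Y$ is binary, it suffices to bound $\mathrm{Var}(\mathbb E[Y\mid X])$ in terms of $\mathrm{Var}(Y)$. Let $m=\mathbb E\,h(X)$, so that $\mathrm{Var}(h(X))\le m(1-m)$.

In (a), $\mathbb EY$ is at least as close to $1/2$ as $m$ is. Hence

$$\mathrm{Var}(\mathbb E[Y\mid X])\le(1-2\delta)^2m(1-m)\le(1-2\delta)^2\,\mathrm{Var}(Y).$$

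In (b),

$$\mathrm{Var}(\mathbb E[Y\mid X])\le\eta^2m(1-m)\le\eta\cdot\eta m(1-\eta m)=\eta\,\mathrm{Var}(Y).\qquad\square$$

By Lemma B.1(a) and Theorem 3.4, the acceptance probability of a $\delta$-noisy circuit can be approximated deterministically in polynomial time when $k(1-2\delta)^2<1$. For comparison, a noisy gate can be simulated without reading its inputs with probability $2\delta$, and changing one input can move its output law by $1-2\delta$. Both backward exploration and disagreement percolation therefore lead to the criterion $k(1-2\delta)<1$.

| Fan-in | Coupling criterion | LMP is polynomial | $\mathsf{prBPP}$-hard |
|---|---|---|---|
| $3$ | $\delta>1/3$ | $\delta>0.2114$ | $\delta<1/6$ |
| $5$ | $\delta>2/5$ | $\delta>0.2764$ | $\delta<7/30$ |
| $7$ | $\delta>3/7$ | $\delta>0.3111$ | $\delta<19/70$ |

The same algorithmic bound holds when the gates are perfect and each wire flips its bit with probability $\delta$. Put a node on each wire and let $\rho=1-2\delta>0$. Wire nodes have coefficient at most $\rho^2$, and gate nodes have coefficient at most $1$. Give weight $1$ to wires, and weight $\sqrt k/\rho$ to gates and inputs. Then Assumption 2.3 holds with $\theta=\rho\sqrt k$ whenever $k\rho^2<1$.

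## C Proof Outline

**Step 1. Compare two local models at one vertex.** We measure the disagreement at $z$ by the $\chi^2$ divergence from one model to the average of the two. This quantity is at most $1$. By (2), (3) and the law of total variance, its value at $z$ is at most a convex combination of its values at $z0$ and $z1$, with weights $1-\eta_{v_z}$ and $\eta_{v_z}$.

**Step 2. Average over the tree.** These weights define a random walk down the exploration tree, and the walk reveals the percolation cluster one node at a time. It ends at a nonempty frontier with probability $\tau_K(U)$.

**Step 3. Bound the cluster size.** Under Assumption 2.3, the total weight of the frontier has negative drift, so $\tau_K(U)$ decays exponentially.

**Step 4. Simulate circuits above the threshold.** When $k\eta>1$, a tree of noisy nodes amplifies any positive signal to a fixed level. Storing each circuit value in $O(\log s)$ nodes then lets a network of size $s\cdot\mathrm{polylog}(s)$ simulate a circuit of size $s$.

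## D Perturbation Bounds

### D.1 Proof of Lemma 3.2

Constraints (1) and (2) are immediate. Every node of $S_{z1}$ is smaller than $v_z$, and $S_{z1}$ contains $\mathrm{pa}(v_z)$. The conditional law of $X_{v_z}$ given $X_{S_{z1}}$ is therefore $W_{v_z}(\cdot\mid X_{\mathrm{pa}(v_z)})$, which gives (3). $\square$

### D.2 Proof of Theorem 3.3

Let $m=(\nu+\nu')/2$. The constraints are linear, so $m$ is also a local model. Since $\nu_z\le2m_z$, we may define

$$D_z:=\chi^2(\nu_z\|m_z)=\mathbb E_{m_z}\big[(\nu_z/m_z-1)^2\big]\in[0,1].$$

**Lemma D.1.** For every internal vertex $z$, with $v=v_z$,

$$D_z\le(1-\eta_v)D_{z0}+\eta_vD_{z1}.$$

*Proof.* Draw $(G,H)\sim m_{z1}$, where $G$ is the assignment to $S_{z0}$ and $H$ is the assignment to $\mathrm{pa}(v)\setminus S_{z0}$. Then draw $Y$ from $W_v(\cdot\mid(G,H)_{\mathrm{pa}(v)})$. Put $f=\nu_{z1}(G,H)/m_{z1}(G,H)$.

Applying (2) and (3) to both $\nu$ and $m$ shows that $G\sim m_{z0}$, that $(G,Y)\sim m_z$, and that

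$$\mathbb E[f\mid G]=\frac{\nu_{z0}(G)}{m_{z0}(G)},\qquad\mathbb E[f\mid G,Y]=\frac{\nu_z(G,Y)}{m_z(G,Y)}.$$

Thus $D_{z1}$, $D_{z0}$ and $D_z$ are the variances of $f$, $\mathbb E[f\mid G]$ and $\mathbb E[f\mid G,Y]$, respectively. The law of total variance gives

$$D_{z1}-D_{z0}=\mathbb E\big[\mathrm{Var}(f\mid G)\big],\qquad D_z-D_{z0}=\mathbb E\big[\mathrm{Var}\big(\mathbb E[f\mid G,Y]\,\big|\,G\big)\big].$$

Now condition on a value of $G$. Then $f$ is a function of $H$, and hence of the input $(G,H)_{\mathrm{pa}(v)}$ to $W_v$. The variable $Y$ is the output of $W_v$ on that input. Definition 2.2 holds for every input law, so

$$\mathrm{Var}\big(\mathbb E[f\mid G,Y]\,\big|\,G\big)\le\eta_v\,\mathrm{Var}(f\mid G).$$

Taking expectations gives $D_z-D_{z0}\le\eta_v(D_{z1}-D_{z0})$, which is the claim. $\square$

Consider the walk that starts at $o$ and moves from an internal vertex $z$ to $z1$ if $v_z$ is open, and to $z0$ otherwise. The nodes $v_z$ along the walk are strictly decreasing, so each step inspects a new node. Given the past, the walk therefore moves to $z1$ with probability $\eta_{v_z}$. Let $Z$ be the leaf where it stops. By Lemma D.1 and induction from the leaves,

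$$D_o\le\mathbb E[D_Z].$$

If $S_Z$ is empty, then $D_Z=0$. Otherwise $D_Z\le1$.

At every stage, the inspected nodes and the frontier are disjoint subsets of $\mathcal C(U)$. If $S_Z$ is nonempty, then $K$ nodes have been inspected and at least one more belongs to $\mathcal C(U)$. Hence $D_o\le\tau_K(U)$. Finally, by the Cauchy–Schwarz inequality,

$$d_{\rm TV}(\nu_o,\nu'_o)=\sum_x|\nu_o(x)-m_o(x)|\le\sqrt{D_o}\le\sqrt{\tau_K(U)}.\qquad\square$$

## E Approximation Bounds

### E.1 Proof of Theorem 3.4

The exploration tree has fewer than $2^{K+1}$ vertices, and each frontier has at most $|U|+kK$ nodes. The program therefore has $O(2^Kq^{|U|+kK})$ variables and constraints, with coefficients of at most $B$ bits. It can be built and solved exactly in time polynomial in this size and $B$. This gives both running times. By Theorem 3.3, it remains to show that $\tau_K(U)\le\varepsilon^2$.

Run the walk of Appendix D.2 without a depth limit. Let $S_i$ be the frontier after $i$ steps. When the frontier becomes empty, the inspected nodes are exactly $\mathcal C(U)$. So $\tau_K(U)$ is the probability that the frontier is still nonempty after $K$ steps.

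**Part (a).** If step $i$ inspects $v$, set

$$\zeta_i=\mathbf 1\{v\text{ is open}\}\sum_{u\in\mathrm{pa}(v)}w_u-w_v .$$

If the walk has already stopped, set $\zeta_i=-1$. Given the past, $\zeta_i$ lies in an interval of length at most $k\bar w$. By Assumption 2.3, its conditional mean is at most $-(1-\theta)$.

Step $i$ increases the total weight of the frontier by at most $\zeta_i$. A nonempty frontier after $K$ steps thus implies

$$\sum_{i\le K}\zeta_i>-\bar w|U|\ge-\frac{(1-\theta)K}{2}.$$

By the Azuma–Hoeffding inequality,

$$\tau_K(U)\le\exp\left(-\frac{(1-\theta)^2K}{2k^2\bar w^2}\right)\le\varepsilon^2 .$$

**Part (b).** We may take $\eta_v=1/k$ for all $v$. Let $\xi_i$ indicate that the $i$-th inspected node is open, and extend this sequence by independent Bernoulli$(1/k)$ variables after the walk stops. Put

$$R_i=|U|+\sum_{j\le i}(k\xi_j-1).$$

While the walk runs, $|S_i|\le R_i$. Both $R_i$ and $R_i^2-(k-1)i$ are martingales.

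Let $L=\sqrt K>|U|$, and let $T$ be the first time at which $R_i=0$ or $R_i\ge L$. Then $0\le R_T\le L+k$. Optional stopping gives $\mathbb ER_T=|U|$, and hence

$$\Pr[R_T\ge L]\le\frac{|U|}{L},\qquad(k-1)\,\mathbb ET\le\mathbb ER_T^2\le(L+k)|U| .$$

A nonempty frontier after $K$ steps forces $R_T\ge L$ or $T>K$. By Markov's inequality,

$$\tau_K(U)\le\frac{|U|}{L}+\frac{(L+k)|U|}{(k-1)K}\le\frac{4|U|}{\sqrt K}\le\varepsilon^2 .\qquad\square$$

### E.2 Proof of Corollary 3.5

Reveal the nodes of a set $S$ in increasing order. Each conditional probability is an average of table entries, so $\mu_S(x)\ge b^{|S|}$ for every $x$. Theorem 3.4(a) with additive error $\varepsilon b^{|S|}/3$ therefore approximates $\mu_S(x)$ within relative error $\varepsilon/3$. Since $b\le1/2$, this takes time $\mathrm{poly}(b^{-|S|},1/\varepsilon,B)$.

For (a), apply this to $S=Q\cup E$ and to $S=E$, and divide. For $\varepsilon\le1$, the quotient has relative error at most $\varepsilon$.

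For (b), the chain rule gives

$$D_{\rm KL}(\mu\|\mu')=\sum_v\sum_x\mu_{\mathrm{pa}(v)}(x)\,D_{\rm KL}\big(W_v(\cdot\mid x)\,\|\,W'_v(\cdot\mid x)\big).$$

All terms are nonnegative, so it suffices to approximate each factor within relative error $\varepsilon/3$. The first factor was treated above. The second is either zero or, by Pinsker's inequality, at least $2^{-O(B)}$. It can therefore be computed to this relative accuracy in polynomial time. $\square$

## F Proof of Theorem 3.6 and Corollary 3.7

We reduce from the following $\mathsf{prBPP}$-complete problem (see Vadhan, 2012). Given a Boolean circuit $\Gamma$, decide whether it accepts a uniform input with probability at least $2/3$ or at most $1/3$. By De Morgan's laws, we may assume that $\Gamma$ consists of $s\ge2$ two-input AND and OR gates applied to literals. The inputs of $\Gamma$ become parentless uniform nodes of the network.

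We treat the two cases together. In case (i), each gate node computes a bit and then resets it to $0$ with probability $1-\eta$. By Lemma B.1(b), such a node belongs to the class, even if its gate is randomized. In case (ii), each gate node is a $\delta$-noisy gate. Define the *signal* of a random bit $Y$, and a constant $\lambda$, by

$$\text{(i)}\ \ \mathrm{sig}(Y)=\Pr[Y=1],\ \ \lambda=\eta;\qquad\text{(ii)}\ \ \mathrm{sig}(Y)=2\Pr[Y=1]-1,\ \ \lambda=1-2\delta .$$

In both cases, the noise multiplies the signal by $\lambda$.

### Step 1: Selectors and amplifiers

A *selector* passes on a uniformly random one of two parents. In case (ii), it is a three-input gate whose third parent is a fresh uniform bit. It maps input signals $y,y'$ to $\lambda(y+y')/2$.

An *amplifier* computes the OR of $k$ parents in case (i), and their majority in case (ii). If the parents are independent with signal $y$, its signal is $F(y)$, where

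$$\text{(i)}\ \ F(y)=\lambda\big(1-(1-y)^k\big);\qquad\text{(ii)}\ \ F(y)=\lambda g_k\int_0^y(1-t^2)^{(k-1)/2}\,dt .$$

In both cases, $F$ is increasing and strictly concave on $[0,1]$, with $F(0)=0$, $F'(0)>1$ and $F(1)=\lambda\le1$. So $F$ has a unique fixed point $y_*\in(0,1]$. In case (ii), $F$ is odd. Put $\gamma=y_*/36$.

**Lemma F.1.** There is a constant $c$ such that $|F^{\circ L}(y)-y_*|\le\gamma$ whenever $0<u\le1/2$, $u\le y\le1$, and $L\ge c\log(1/u)$.

*Proof.* Let $a=y_*/2$ and $\kappa=F(a)/a>1$. By concavity, $F(t)\ge\kappa t$ on $[0,a]$. Since $F$ is increasing, $F^{\circ j}(y)\ge\min\{a,\kappa^ju\}$. Thus the iterates lie in $[a,1]$ after $O(\log(1/u))$ steps. From then on they are squeezed between the iterates of $a$ and of $1$, both of which converge to $y_*$. $\square$

A *gadget* is a tree of new nodes whose bottom nodes may read nodes built earlier. We always compute its signal conditionally on all earlier nodes. Under this conditioning, disjoint subtrees are independent. To *amplify* a gadget for $L$ levels is to feed $k^L$ fresh copies of it into a complete $k$-ary tree of amplifiers. This applies $F^{\circ L}$ to its signal.

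### Step 2: Encoding bits

Set $y_1=y_*$. Set $y_0=0$ in case (i) and $y_0=-y_*$ in case (ii). A gadget *represents* the bit $\beta$ if its signal is within $\gamma$ of $y_\beta$. In case (i) with $\beta=0$, we require the signal to be exactly $0$.

A gate node that copies or negates an input of $\Gamma$ has signal $\lambda$ when the literal is true. When the literal is false, its signal is $0$ in case (i) and $-\lambda$ in case (ii). Amplifying it for $O(1)$ levels therefore represents the literal. Constants are represented in the same way.

Let $N=2^\ell$ be the least power of two with $2s\exp(-Ny_*^2/18)\le\gamma$, so that $N=O(\log s)$. Each gate of $\Gamma$ will be stored in a *bundle* of $N$ nodes. The *empirical signal* of a bundle is the signal of a uniformly random one of its realized values. The bundle is *good for $\beta$* if its empirical signal is within $y_*/2$ of $y_\beta$. In case (i) with $\beta=0$, we require all its values to be $0$.

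A complete binary tree of selectors over a bundle has signal $\lambda^\ell$ times the empirical signal. Suppose the bundle is good for $\beta$. If $\beta=1$, this signal is at least $\lambda^\ell y_*/2$. If $\beta=0$, it is $0$ in case (i), and at most $-\lambda^\ell y_*/2$ in case (ii). By Lemma F.1, amplifying for $O(\ell)$ levels gives a gadget of size $N^{O(1)}$ that represents $\beta$.

### Step 3: Simulating one gate

Take disjoint gadgets, with signals $u$ and $u'$, that represent the two inputs of a gate of $\Gamma$. Let $\beta$ be the correct output of the gate.

In case (i), join them by an AND or OR node. Its signal is $\lambda uu'$ or $\lambda(u+u'-uu')$, respectively. This is exactly $0$ if $\beta=0$, and at least $\lambda y_*^2/4$ if $\beta=1$.

In case (ii), add a third gadget, with signal $u''$, that represents $0$ for an AND gate and $1$ for an OR gate. Join the three by a majority node. Its signal is $\lambda M(u,u',u'')$, where

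$$M(u,u',u'')=\tfrac12\,(u+u'+u''-uu'u'').$$

At points of $\{\pm y_*\}^3$, the function $M$ has the sign of the majority and absolute value at least $y_*/2$. On $[-1,1]^3$, it is $1$-Lipschitz in each coordinate. Since $3\gamma\le y_*/4$, the signal has the sign of $y_\beta$ and absolute value at least $\lambda y_*/4$.

In both cases, $O(1)$ further levels of amplification give a gadget that represents $\beta$. The bundle of the gate consists of the top nodes of $N$ fresh copies of this gadget. Each copy reads the bundles or literals that feed the gate.

### Step 4: Simulating the circuit

The network has $O(s)\cdot N^{O(1)}$ nodes besides the inputs, and it can be built in deterministic polynomial time. Fix an input $r$ of $\Gamma$, and go through the gates in topological order.

Condition on the earlier nodes, and suppose that all earlier bundles are good for their values under $r$. The nodes of the next bundle are then independent, and each represents the correct bit. By Hoeffding's inequality, their empirical signal differs from their common signal by more than $y_*/3$ with probability at most $2\exp(-Ny_*^2/18)$. Otherwise the bundle is good, because $\gamma+y_*/3\le y_*/2$. In case (i), a bundle for the bit $0$ is identically zero. By a union bound, all bundles are good with probability at least $1-\gamma$.

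Let $v$ be any node in the bundle of the output gate. Signals lie in $[-1,1]$, so the signal of $X_v$ given $r$ is within $\gamma+2\gamma$ of $y_{\Gamma(r)}$. Averaging over $r$ gives

$$\Big|\,\mathrm{sig}(X_v)-y_0-(y_1-y_0)\Pr_r[\Gamma(r)=1]\,\Big|\le3\gamma .$$

Since $(y_1-y_0)/3\ge12\gamma$, the possible signals on yes-instances and on no-instances are separated by at least $6\gamma$. The possible values of $\Pr[X_v=1]$ are then separated by at least $3\gamma$. An estimate within $\varepsilon_0=\gamma$, compared with a fixed rational threshold, decides the instance. This proves Theorem 3.6. $\square$

### Step 5: Proof of Corollary 3.7

The first two items are Theorem 3.4(a) and (b). In the third, a deterministic polynomial-time algorithm for error $\varepsilon_0$ gives $\mathsf{prBPP}=\mathsf{prP}$ by Theorem 3.6(i).

Conversely, consider the promise problem of distinguishing $\Pr[X_v=1]\ge t+\varepsilon/2$ from $\Pr[X_v=1]\le t$, with $1/\varepsilon$ given in unary. Forward sampling places it in $\mathsf{prBPP}$. If $\mathsf{prBPP}=\mathsf{prP}$, solving it for the $O(1/\varepsilon)$ multiples $t$ of $\varepsilon/2$ in $[0,1]$ determines $\Pr[X_v=1]$ within $\varepsilon$ in deterministic polynomial time. $\square$
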